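\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}
\def\der{\partial}\def\t{\otimes}\def\v{\varphi}\def\g{\gamma}\def\s{\sigma}
\def\O{\Omega}\def\L{\Lambda}\def\ra{\rightarrow}
\def\ga{\mathfrak{a}}\def\gc{\mathfrak{c}}\def\ggu{\mathfrak{u}}
\def\Bir{{\rm Bir}}\def\Aut{{\rm Aut}}\def\Der{{\rm Der}}\def\Div{{\rm Div}}
\def\PGL{{\rm PGL}}\def\GL{{\rm GL}}\def\Sym{{\rm Sym}}\def\Gal{{\rm Gal}}
\def\Cr{{\rm Cr}}\def\bH{{\bf H}}\def\oF{\overline{F}}\def\tg{\widetilde{\g}}

\begin{document}

\title{Triangular polynomial derivations and abstract homomorphisms between groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
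\maketitle

\begin{abstract}
Let $X=Z\times\P^n$, where $Z$ is any complex variety and $n\geq 3$, and let $Y$ be a complex variety of any dimension. It is proved that every homomorphism of abstract groups $\Bir(X)\ra\Bir(Y)$ that is nontrivial on $\PGL_{n+1}(\C)$ gives a rational map from $Y$ to a product of symmetric powers of $X$, twisted by field embeddings $\C\ra\C$. This map is equivariant for a subgroup that contains the projective, monomial and tame transformations and the whole of $\Bir(Z\times\P^{n-2})$. No continuity or algebraicity is assumed. The statement is false for $n=2$, and equivariance for all of $\Bir(X)$ is false in general. The proof rests on a theorem about the Lie algebras $\ggu_n$ of triangular derivations: compatible actions of their permuted copies by rational vector fields are supported at finitely many points. The same theorem identifies the nonzero endomorphisms of the Lie algebras of polynomial and of divergence-free vector fields with Keller maps.

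$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Triangular systems of vector fields.
\item Abstract actions of vector groups are unipotent.
\item Homomorphisms between groups of birational transformations.
\item Endomorphisms of Lie algebras of polynomial derivations.
\end{enumerate}
\end{abstract}

\section{Introduction}

The following notation is fixed for the whole paper. Varieties are complex, irreducible and projective unless stated otherwise; $K$ is a field of characteristic zero; $P_n:=K[x_1,\ldots,x_n]$ and $Q_n:=K(x_1,\ldots,x_n)$; $\der_i:=\der/\der x_i$; $R_i$ is the polynomial $K$-algebra in all the variables except $x_i$, $K_i$ is its field of fractions, and $R_{ij}:=R_i\cap R_j$; $Y$ is a variety of dimension $m$, $L:=\C(Y)$, and $\O$ is an algebraic closure of $L$; $T:=\Der_\C(L)$ is the $m$-dimensional $L$-space of rational vector fields on $Y$, each of which extends uniquely to $\O$. The group $\Bir(Y)$ is identified with $\Aut_\C(L)$ by $g\mapsto(g^{-1})^*$, and $\Cr_n:=\Bir(\P^n)$ is the Cremona group.

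Bavula \cite{Bav-Un} found the ideals and compared the factor algebras of the Lie algebra
$$\ggu_n:=K\der_1+P_1\der_2+\cdots+P_{n-1}\der_n$$
of triangular polynomial derivations. In \cite{Bav-Mon} he showed that its monomorphisms are automorphisms. Behind such results stands a general rigidity problem for the Lie algebras and groups that are built from triangular derivations:

\medskip
{\em In what ways can they act on another variety $Y$, of arbitrary dimension?}
\medskip

For groups of birational transformations the following is known. Cantat \cite{Cantat} classified the abstract homomorphisms $\PGL_{n+1}(\C)\ra\Bir(Y)$ for $\dim Y\leq n$. Urech \cite{Urech} treated the case $\dim Y=n+1$ for homomorphisms $\Cr_n\ra\Bir(Y)$ that are algebraic on $\PGL_{n+1}(\C)$, and determined them on the subgroup generated by projective and monomial maps. Abstract {\em isomorphisms} $\Bir(X)\simeq\Bir(Y)$ are studied in \cite{RUvS,CERUvS}. For homeomorphism and diffeomorphism groups of manifolds, Chen and Mann \cite{Chen-Mann} showed that the orbits of actions on other manifolds lie over configuration spaces. The main result of this paper is a birational counterpart of their theorem, valid for arbitrary homomorphisms and with no bound on $\dim Y$.

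Let $X=Z\times\P^n$ and $K=\C(Z)$, so that $\Bir(X)=\Aut_\C(Q_n)$. For $f\in K_i$, let $e_i(f):=\exp(f\der_i)$ be the automorphism that fixes $K_i$ and sends $x_i$ to $x_i+f$. An element $\g\in\Bir(X)$ is called {\em $i$-affine} if
$$\g(K_i)=K_i\quad{\rm and}\quad\g(x_i)\in K_i^*x_i+K_i.$$
The {\em elementary subgroup} $E(X)$ is generated by all the $e_i(f)$ and by the elements that are $i$-affine for at least two values of $i$. For $n\geq3$ it contains $\PGL_{n+1}(K)$, the monomial group $\GL_n(\Z)$, the tame automorphisms of $P_n$ and the whole group $\Bir(Z\times\P^{n-2})$ (Lemma \ref{Elem}). For a field embedding $\s:\C\ra\C$, base change along $\s$ is denoted by $X^\s$ and $\g^\s$.

\begin{itemize}
\item (Theorem \ref{Main}, Corollary \ref{Geom}) {\em Let $n\geq3$ and let $\rho:\Bir(X)\ra\Bir(Y)$ be a homomorphism of abstract groups that is nontrivial on $\PGL_{n+1}(\C)$. Then there are field embeddings $\s_1,\ldots,\s_s:\C\ra\C$ ($s\geq1$), positive integers $r_1,\ldots,r_s$ with $n(r_1+\cdots+r_s)\leq\dim Y$, and a rational map
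$$\pi:Y\dashrightarrow\Sym^{r_1}(X^{\s_1})\times\cdots\times\Sym^{r_s}(X^{\s_s})$$
such that $\pi\circ\rho(\g)=(\Sym^{r_1}\g^{\s_1},\ldots,\Sym^{r_s}\g^{\s_s})\circ\pi$ for all $\g\in E(X)$. The points of the cycles lie over the generic point of $X$, and $\pi$ is dominant when $X=\P^n$.}
\end{itemize}

Since $Z$ is arbitrary, the theorem applies in every stable birational class. For $n=3$, for instance, it controls the action of all of $\Bir(Z\times\P^1)$. It does not describe the action along the fibres of $\pi$. Two of its restrictions cannot be removed: Gizatullin's action of $\Cr_2$ on conics \cite{Giz} shows that it fails for $n=2$, and the free product decomposition of Zikas \cite{Zikas} shows that $E(X)$ cannot be replaced by $\Bir(X)$. See the end of Section \ref{GROUPS}.

The map $\pi$ is constructed from Lie algebras. Permuting the variables gives $n!$ copies of $\ggu_n$. A {\em triangular system} is a family of additive maps $\xi_i:R_i\ra T$ that satisfy the relations holding among the derivations $f\der_i$ in the last two layers $P_{n-2}\der_{n-1}+P_{n-1}\der_n$ of these copies.

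\begin{itemize}
\item (Theorem \ref{Points}) {\em For $n\geq3$ and every nonzero triangular system, the ring homomorphisms $\v:P_n\ra\O$ that intertwine each $f\der_i$ with $\xi_i(f)$ form a finite non-empty set. The elements $\v(x_i)$ are algebraically independent.}
\item (Proposition \ref{Unip}) {\em In any abstract birational action of a group $V\rtimes\C^*$, where $V$ is a complex vector space, the elements of $V$ act unipotently.}
\end{itemize}

The second result turns an abstract homomorphism into a triangular system. Its proof builds on the structure of commutative subgroups of $\Bir(Y)$ established in \cite{RUvS}, and on the countability argument used there. In the proof of the first, points are recovered from subspaces of finite codimension, an idea that goes back to Shanks and Pursell \cite{SP} and Grabowski \cite{Grab}.

In Section \ref{ENDO} we return to the question of whether the theorem of \cite{Bav-Mon} holds for larger Lie algebras (see \cite{Bav-Dn,KR}).

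\begin{itemize}
\item (Corollary \ref{Keller}) {\em For $n\geq3$, the nonzero endomorphisms of the Lie algebra of complex polynomial vector fields in $n$ variables, and of its divergence-free subalgebra, are exactly the pull-backs along polynomial maps with constant nonzero Jacobian.}
\end{itemize}

\section{Triangular systems of vector fields}\label{LIE}

In this section $n\geq3$, and we attach a finite set of points to every nonzero triangular system (Theorem \ref{Points}). The points are found first on the $n$ coordinate hyperplanes and are then glued.

\medskip
{\it Definition}. A {\em triangular system} on $Y$ is a family of additive maps $\xi_i:R_i\ra T$ $(1\leq i\leq n)$ such that
\begin{equation}\label{Rel}
[\xi_i(f),\xi_i(h)]=0,\qquad[\xi_j(g),\xi_i(h)]=\xi_i(g\,\der_jh)
\end{equation}
for all $i\neq j$, $f,h\in R_i$ and $g\in R_{ij}$.
\medskip

The maps $\xi_i$ are $\Q$-linear, and no further linearity is assumed. Put
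$$\L_i:=L\t_\Q R_i,\qquad\L_{ij}:=L\t_\Q R_{ij},\qquad\Phi_i:\L_i\ra T,\;\;a\t f\mapsto a\,\xi_i(f).$$
Let $\ga_i:=\{u\in\L_i\,|\,\Phi_i(u\L_i)=0\}$ be the largest ideal contained in the kernel of the $L$-linear map $\Phi_i$. A ring homomorphism $\psi:R_i\ra\O$ gives the $L$-algebra homomorphism $\widehat\psi:\L_i\ra\O$, $a\t f\mapsto a\psi(f)$. Put
$$S_i:=\{\psi:R_i\ra\O\,|\,\widehat\psi(\ga_i)=0\}.$$

\begin{theorem}\label{Points}
Let $(\xi_i)$ be a nonzero triangular system, and let $S$ be the set of ring homomorphisms $\v:P_n\ra\O$ such that
\begin{equation}\label{Inter}
\xi_i(f)(\v(h))=\v(f\,\der_ih)\quad{\rm for\;all}\;\;i,\;\;f\in R_i,\;\;h\in P_n.
\end{equation}
\begin{enumerate}
\item The set $S$ is finite, non-empty and stable under $\Gal(\O/L)$.
\item For each $i$, the ideal $\ga_i$ has finite codimension over $L$, and restriction is a bijection $S\ra S_i$. A ring homomorphism $P_n\ra\O$ belongs to $S$ as soon as its restriction to $R_i$ belongs to $S_i$ for two values of $i$.
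\item The $n|S|$ elements $\v(x_i)$ are algebraically independent over the field generated by $\C$ and all the $\v(K)$, $\v\in S$. In particular, $n|S|\leq m$ and each $\v\in S$ extends to an embedding $Q_n\ra\O$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas. A vector field $\theta\in T$ acts on $\L_i$ as the derivation $\theta\t1$, and we write $\theta u$ for the result.

\begin{lemma}\label{Finite}
\begin{enumerate}
\item $\dim_L(\L_i/\ga_i)<\infty$ for all $i$.
\item For $i\neq j$, the sets $S_i$ and $S_j$ have the same set of restrictions to $R_{ij}$.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Let $i\neq j$, $h\in R_i$ and $\theta:=\xi_i(h)$. For $a\in L$ and $g\in R_{ij}$, (\ref{Rel}) gives
$$[a\xi_j(g),\theta]=a\,\xi_i(g\der_jh)-\theta(a)\xi_j(g).$$
Hence
\begin{equation}\label{Key}
\Phi_i(u\cdot(1\t\der_jh))=[\Phi_j(u),\theta]+\Phi_j(\theta u)\quad{\rm for\;all}\;\;u\in\L_{ij}.
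\end{equation}
Put
$$N:=\{u\in\L_{ij}\,|\,\Phi_j(u)=0\;\;{\rm and}\;\;\Phi_j(\eta u)=0\;\;{\rm for\;all}\;\;\eta\in T\}.$$
On $\L_{ij}\cap\ker\Phi_j$, the map $u\mapsto(\eta\mapsto\Phi_j(\eta u))$ is an $L$-linear map to ${\rm End}_L(T)$. So $N$ is an $L$-subspace of $\L_{ij}$ of codimension at most $m+m^2$. As $\der_j(R_i)=R_i$, (\ref{Key}) shows that $N\subseteq\ga_i$. Thus the image of $\L_{ij}$ in $\L_i/\ga_i$ is finite dimensional.

Since $n\geq3$, there is an index $l\neq i,j$, and $R_i$ is generated by $R_{ij}$ and $R_{il}$. Therefore the commutative algebra $\L_i/\ga_i$ is generated by two finite dimensional subalgebras, and so is finite dimensional.

2. If $u,v\in\ga_j\cap\L_{ij}$, then $\eta(uv)=(\eta u)v+u(\eta v)\in\ga_j$ for all $\eta\in T$. Hence
$$(\ga_j\cap\L_{ij})^2\subseteq N\subseteq\ga_i\cap\L_{ij}.$$
By symmetry, $\ga_i\cap\L_{ij}$ and $\ga_j\cap\L_{ij}$ have the same radical. The extension $\L_{ij}/(\ga_i\cap\L_{ij})\subseteq\L_i/\ga_i$ is finite, so every $\O$-point of the smaller algebra extends to the larger one. The same holds for $j$, and statement 2 follows. $\Box$

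\begin{lemma}\label{Deriv}
Let $\psi\in S_i$ and $j\neq i$.
\begin{enumerate}
\item $\xi_i(f)(\psi(h))=0$ and $\xi_j(g)(\psi(h))=\psi(g\der_jh)$ for all $f,h\in R_i$ and $g\in R_{ij}$.
\item The element $\psi$ of $S_i$ is determined by the single value $\psi(x_j)$.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Let $(\theta,\delta)$ be either $(\xi_i(f),0)$ or $(\xi_j(g),g\der_j)$, and let $D:=\theta\t1+1\t\delta$, a derivation of $\L_i$. By (\ref{Rel}), $\Phi_i(Du)=[\theta,\Phi_i(u)]$. So $\ker\Phi_i$ is $D$-stable. Then $\ga_i$ is $D$-stable too, because $(Du)v=D(uv)-u\,Dv$.

In characteristic zero, a derivation of an Artinian algebra preserves the nilradical and kills the idempotents, so it preserves each maximal ideal. Hence $D$ induces a derivation of the field $\widehat\psi(\L_i)$. This derivation extends $\theta$, and the field is finite over $L$, so it is the canonical extension of $\theta$. Therefore $\theta(\psi(h))=\psi(\delta h)$.

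2. By statement 1, $\psi(g)=\xi_j(g)(\psi(x_j))$ for $g\in R_{ij}$, and $R_i=R_{ij}[x_j]$. $\Box$

\medskip
{\bf Proof of Theorem \ref{Points}}. By Lemma \ref{Finite}, the sets $S_i$ are finite. One of them is non-empty because some $\xi_i\neq0$, hence all of them are. Let $S'$ be the set of ring homomorphisms $\v:P_n\ra\O$ with $\v|_{R_i}\in S_i$ for all $i$.

{\em Step 1: If $\v|_{R_i}\in S_i$ for two values of $i$, then $\v\in S'$}.

After renumbering, these values are $1$ and $2$. Let $l\geq3$. By Lemma \ref{Finite}.(2), there is $\chi\in S_l$ that agrees with $\v$ on $R_{1l}$, and there is $\psi\in S_2$ that agrees with $\chi$ on $R_{2l}$. Put $b:=\chi(x_1)=\psi(x_1)$. Applying Lemma \ref{Deriv}.(1) to $\psi$, $\chi$ and $\v|_{R_1}$, we get
$$\xi_1(x_l)(b)=\psi(x_l),\quad\xi_2(x_l)(b)=0,\quad\xi_1(x_2)(b)=\chi(x_2)=\v(x_2),\quad\xi_2(x_l)(\v(x_2))=\v(x_l).$$
By (\ref{Rel}), $\xi_1(x_l)=[\xi_2(x_l),\xi_1(x_2)]$. Evaluating this at $b$ gives $\psi(x_l)=\v(x_l)$, and so $\psi=\v|_{R_2}$ by Lemma \ref{Deriv}.(2). Thus $\chi(x_1)=\v(x_1)$. As $R_l=R_{1l}[x_1]$, we conclude that $\v|_{R_l}=\chi\in S_l$.

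{\em Step 2: Restriction $S'\ra S_i$ is a bijection}.

Choose $j,l$ such that $i,j,l$ are distinct. An element of $S_i$ agrees on $R_{ij}$ with an element of $S_j$. Together they define a homomorphism $P_n\ra\O$, which lies in $S'$ by Step 1. Conversely, if $\v\in S'$, then $\v|_{R_i}$ determines $\v(x_l)$. By Lemma \ref{Deriv}.(2) it determines $\v|_{R_j}$, and hence $\v$.

{\em Step 3: $S=S'$}.

If $\v\in S$ and $u\in\L_i$, then $\widehat\v(u)=\Phi_i(u)(\v(x_i))$, which vanishes for $u\in\ga_i$. So $S\subseteq S'$.

Let $\v\in S'$. Both sides of (\ref{Inter}) are derivations in $h$ along $\v$, and both vanish for $h\in R_i$. So it is enough to take $h=x_i$. By Lemma \ref{Deriv}.(1) applied to $\v|_{R_j}$,
\begin{equation}\label{Part}
\xi_i(f)(\v(x_i))=\v(f)\quad{\rm if}\;\;f\in R_{ij}\;\;{\rm for\;some}\;\;j\neq i.
\end{equation}
Let $i,j,l$ be distinct. The ring $R_i$ is additively generated by the elements $f=gx_j^d$ with $g\in R_{ij}$ and $d\geq0$. Put $p:=x_j^{d+1}/(d+1)\in R_{il}$. Then $\xi_i(f)=[\xi_j(g),\xi_i(p)]$, and $\xi_j(g)(\v(x_i))=0$ by Lemma \ref{Deriv}.(1). By (\ref{Part}) and the same lemma,
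$$\xi_i(f)(\v(x_i))=\xi_j(g)(\v(p))=\v(g\der_jp)=\v(f).$$
Hence $\v\in S$. The sets $S_i$ are Galois-stable, so statements 1 and 2 are proved.

{\em Step 4: Statement 3}.

Let $K'$ be the field generated by $\C$ and the $\v(K)$. By (\ref{Inter}), every $\xi_i(f)$ vanishes on $K'$. An algebraic dependence would give a nontrivial linear relation $\sum_{\v,j}c_{\v,j}\,d\v(x_j)=0$ among differentials of $\O$ over $K'$. Contracting it with $\xi_i(f)$ gives
$$\sum_{\v\in S}c_{\v,i}\,\v(f)=0\quad{\rm for\;all}\;\;f\in R_i.$$
The restrictions $\v|_{R_i}$ are distinct by Step 2. By Dedekind's lemma on the independence of characters, all $c_{\v,i}$ are zero, a contradiction. $\Box$

\section{Abstract actions of vector groups are unipotent}\label{UNI}

This section provides the passage from abstract group actions to vector fields (Proposition \ref{Unip}).

\medskip
{\bf Logarithms}. We call $u\in\Aut_\C(L)$ {\em unipotent} if $L$ is the field of fractions of a $u$-stable $\C$-subalgebra $B$ on which $u-1$ is locally nilpotent. In this case, for each $b\in L$ there is a unique rational function $b(t)\in L(t)$ that is regular at every integer $t$ and takes the value $u^t(b)$ there. For $b\in B$ it is the polynomial $\sum_k\binom tk(u-1)^k(b)$, and in general it is a quotient of two such polynomials.

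By uniqueness, $b\mapsto b(t)$ is a ring homomorphism that does not depend on $B$. Hence $\log(u):b\mapsto b'(0)$ is an element of $T$. On $B$ it is given by the usual logarithmic series. The Taylor expansion of $b(t)$ at $0$ is $\exp(t\log u)(b)$, since both are ring homomorphisms $L\ra L[[t]]$ and they agree on $B$.

\begin{lemma}\label{Log}
Let $u\in\Aut_\C(L)$ be unipotent.
\begin{enumerate}
\item $\log(wuw^{-1})=w\log(u)w^{-1}$ for all $w\in\Aut_\C(L)$.
\item If a power of $\log u$ kills $b\in L$, then $u(b)=\exp(\log u)(b)$. In particular, $\log u=0$ only if $u=1$.
\item If $\theta,\theta_0,\ldots,\theta_d\in T$ and $u^t\theta u^{-t}=\sum_kt^k\theta_k$ for all $t\in\Z$, then $[\log u,\theta]=\theta_1$.
\end{enumerate}
\end{lemma}

{\it Proof}. Statement 1 holds because the definition is intrinsic. In statement 2, the Taylor expansion of $b(t)$ is a polynomial, and we put $t=1$.

3. Let $b\in B$. The equality $u^t(\theta b)=\sum_kt^k\theta_k(u^tb)$ holds for all integers $t$, so it is an equality of rational functions of $t$. Its derivative at $0$ reads $\log(u)(\theta b)=\theta(\log(u)b)+\theta_1(b)$. Two derivations that agree on $B$ are equal. $\Box$

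\medskip
{\bf Results used in the proof}. The group $\Bir(Y)$ carries the Zariski topology, in which conjugations are homeomorphisms and the closure of a commutative subgroup is a commutative subgroup.

(a) A subgroup of $\Bir(Y)$ and its closure have the same invariants in $L$. The identity component of a closed subgroup has countable index \cite[Section 2]{RUvS}.

(b) Let $H\subseteq\Bir(Y)$ be closed, connected and commutative, and let $F:=L^H$. Then $F$ is algebraically closed in $L$. The closure of the image of $H$ in $\Aut_{\oF}(L\t_F\oF)$ is a connected commutative algebraic group $\bH$ over $\oF$ \cite[Section 3]{RUvS}. By Weil's regularization theorem \cite{Weil}, $\bH$ acts regularly and faithfully on a model of $L\t_F\oF$. It has no nonconstant invariants, so it has a dense orbit, which is free by commutativity. Thus $L\t_F\oF\simeq\oF(\bH)$, with $H$ acting by translations.

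(c) (The Lang--N\'eron theorem, see \cite{Conrad}.) Let $J$ be an abelian variety over a finitely generated extension $F'$ of $\C$. Then there is a complex abelian variety $J_0$ such that $(J_0)_{F'}\subseteq J$ and $J(F')/J_0(\C)$ is finitely generated. Moreover, complex abelian varieties acquire no new homomorphisms after an extension of $\C$.

\begin{proposition}\label{Unip}
Let $V$ be a complex vector space, of any dimension, on which $\C^*$ acts by scalars. Let $\rho:V\rtimes\C^*\ra\Bir(Y)$ be a homomorphism of abstract groups. Then $\rho(v)$ is unipotent for all $v\in V$, and the map $v\mapsto\log\rho(v)$ is additive.
\end{proposition}

{\it Proof}. The group $A:=\rho(V)$ is commutative and divisible.

{\em Step 1: The closure of $A$ is connected}.

Let $H$ be its identity component. By (a), the subgroup $\{v\in V\,|\,\rho(v)\in H\}$ has countable index in $V$, so it contains a nonzero vector of every line. It is also stable under $\C^*$, since $\rho(\C^*)$ normalizes $H$. Hence it is equal to $V$.

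Now $F:=L^A=L^H$, and (b) gives $L\t_F\oF=\oF(\bH)$ with $A\subseteq\bH(\oF)$. The invariants of $A$ in this field are the elements of $\oF$, so $A$ is Zariski dense in $\bH$. Choose a finite Galois extension $F'/F$ over which $\bH$, the identification of fields and a splitting of the maximal torus of $\bH$ are defined. Then $L\t_FF'=F'(\bH)$ and $A\subseteq\bH(F')$.

{\em Step 2: Squaring on $A$ extends to a semilinear automorphism of $\bH$}.

Let $s$ be the image under $\rho$ of $2\in\C^*$, so that $sas^{-1}=a^2$ for all $a\in A$. The automorphism $s$ preserves $F$. Extend $s|_F$ to an automorphism $\overline s$ of $\oF$ over $\C$. Then $s\t\overline s$ defines a birational map between $\bH$ and its conjugate by $\overline s$, and this map intertwines the translations by dense subgroups.

The locus where this map or its inverse is undefined is a proper closed subset stable under a dense subgroup, so it is empty. By density again, the map is a translation composed with an isomorphism of algebraic groups. Hence there is an automorphism $\alpha$ of $\bH(\oF)$ such that $\alpha(a)=a^2$ for $a\in A$, and $\alpha$ is the composition of the action of $\overline s$ on points with an isomorphism of algebraic groups.

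{\em Step 3: $\bH$ is a vector group}.

Let $J$ be the quotient of $\bH$ by its largest connected affine subgroup. It is an abelian variety, and $\alpha$ acts on $J(\oF)$. A finitely generated abelian group has no nontrivial divisible subgroup, so by (c) the image of $A$ lies in $J_0(\C)$. This image is dense, hence $J=(J_0)_{F'}$.

The automorphism $\overline s$ fixes $J_0(\C)$. So, by (c), $\alpha$ acts on $J_0(\C)$ as an automorphism of the algebraic group $J_0$. This automorphism agrees with multiplication by $2$ on a dense subset, and therefore everywhere. Multiplication by $2$ is injective only if $J_0=0$. Thus $\bH=\mathbb{G}_a^r\times\mathbb{G}_m^l$.

The group $F'^*/\C^*$ embeds in the group of divisors of a normal projective model of $F'$, so it has no nontrivial divisible subgroup. Hence the image of $A$ in $\mathbb{G}_m^l$ lies in $(\C^*)^l$. On this group $\alpha$ acts by a matrix in $\GL_l(\Z)$, and it agrees with squaring on a dense subset. Therefore $l=0$.

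{\em Step 4: Descent to $L$}.

By Step 3, $L\t_FF'=F'(z_1,\ldots,z_r)$ and $A$ acts by translations of the $z_j$. Let $B'$ be the set of elements of this field that are killed by a power of the augmentation ideal of $\Z[A]$. It is an $A$-stable $F'$-subalgebra containing the $z_j$, and it is stable under $\Gal(F'/F)$. Hence $B'=B\t_FF'$ where $B:=B'\cap L$.

The field ${\rm Frac}(B)\t_FF'$ contains $B'$, so it is $L\t_FF'$. Thus ${\rm Frac}(B)=L$. All the elements of $A$ act on $B$ as commuting locally unipotent operators, so they are unipotent and their logarithms add. $\Box$

\section{Homomorphisms between groups of birational transformations}\label{GROUPS}

The two previous sections are now combined to prove the main result. Here $n\geq3$, $X=Z\times\P^n$ and $K=\C(Z)$. For $q\in K_i^*$, let $d_i(q)$ be the automorphism of $Q_n$ that fixes $K_i$ and sends $x_i$ to $qx_i$.

\begin{lemma}\label{Elem}
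The group $E(X)$ contains the tame automorphisms of $P_n$ and the groups $\PGL_{n+1}(K)$, $\GL_n(\Z)$ and $\Bir(Z\times\P^{n-2})$.
\end{lemma}

{\it Proof}. The tame group, which contains the affine group, is generated by the $e_i(f)$ with $f\in R_i$ and the diagonal matrices. The latter are $i$-affine for all $i$.

The group $\PGL_{n+1}(K)$ is generated by the affine group and the map $(1/x_1,x_2/x_1,\ldots,x_n/x_1)$, which is $i$-affine for all $i\geq2$.

The group $\GL_n(\Z)$ is generated by the permutations and the maps $x_1\mapsto x_1^{-1}$ and $x_1\mapsto x_1x_2$. The first of these two maps is $2$-affine and $3$-affine, and the second is $1$-affine and $3$-affine.

Finally, the elements of $\Bir(Z\times\P^{n-2})$, extended by fixing $x_{n-1}$ and $x_n$, are $(n-1)$-affine and $n$-affine. $\Box$

\begin{theorem}\label{Main}
Let $\rho:\Bir(X)\ra\Bir(Y)$ be a homomorphism of abstract groups that is nontrivial on $\PGL_{n+1}(\C)$. Then there is a finite non-empty set $S$ of field embeddings $Q_n\ra\O$, stable under $\Gal(\O/L)$, with the following properties.
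\begin{enumerate}
\item $\v(\C)\subseteq\C$ for all $\v\in S$.
\item The elements $\v(x_i)$ $(\v\in S$, $1\leq i\leq n)$ are algebraically independent over the field generated by $\C$ and all the $\v(K)$.
\item For every $\g\in E(X)$ and every extension $\tg$ of $\rho(\g)$ to $\O$,
\begin{equation}\label{Equiv}
\{\tg\circ\v\,|\,\v\in S\}=\{\v\circ\g\,|\,\v\in S\}.
\end{equation}
\end{enumerate}
\end{theorem}

{\it Proof}. {\em Step 1: The triangular system}.

For $\lambda\in\C^*$ we have $d_i(\lambda)^{-1}e_i(f)d_i(\lambda)=e_i(\lambda f)$. So Proposition \ref{Unip}, with $V=K_i$, gives additive maps
$$\xi_i:K_i\ra T,\qquad\xi_i(f):=\log\rho(e_i(f)).$$
Let $\g$ be $i$-affine, say $\g(x_i)=cx_i+c'$ with $c\in K_i^*$ and $c'\in K_i$. Then $\g\der_i\g^{-1}=c^{-1}\der_i$, and so $\g e_i(f)\g^{-1}=e_i(c^{-1}\g(f))$. By Lemma \ref{Log}.(1),
\begin{equation}\label{Conj}
\rho(\g)\,\xi_i(f)\,\rho(\g)^{-1}=\xi_i(c^{-1}\g(f)).
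\end{equation}
For $g\in R_{ij}$, $h\in R_i$ and $t\in\Z$, the automorphism $e_j(g)^t$ is $i$-affine with $c=1$, and it sends $h$ to $\sum_kt^k(g\der_j)^k(h)/k!$. Thus (\ref{Conj}) and Lemma \ref{Log}.(3) give the second relation in (\ref{Rel}). The first is obtained in the same way from $\g=e_i(f)^t$. The group $\PGL_{n+1}(\C)$ is simple, so $\rho(e_1(1))\neq1$ and $\xi_1(1)\neq0$.

Hence the restrictions of the $\xi_i$ to the $R_i$ form a nonzero triangular system. Let $S$ be its set of points, extended to $Q_n$. By Theorem \ref{Points}, $S$ is finite, non-empty and Galois-stable, and statement 2 holds.

As $S$ is finite and Galois-stable, each $\v\in S$ takes values in a finite extension $L'$ of $L$. The nonzero elements of $\v(\C)$ have roots of all orders in $L'$, so they have no zeros or poles on a normal projective model of $L'$. This proves statement 1.

Condition (\ref{Equiv}) does not depend on the choice of $\tg$, and the elements $\g$ that satisfy it form a subgroup. It remains to check it on the generators of $E(X)$.

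{\em Step 2: The ideals $\ga_i$ also control rational coefficients}.

Extend $\Phi_i$ to the localization $\L_i':=L\t_\Q K_i$ of $\L_i$ by the same formula. We claim that $\ga_i':=\ga_i\L_i'$ is the largest ideal of $\L_i'$ in its kernel.

Let $0\neq q\in R_i$, and put $\gc:=(\rho(d_i(q))\t1)(\ga_i)$. This is an ideal of $\L_i$ of the same finite codimension as $\ga_i$. Applying (\ref{Conj}) to $\g=d_i(q)$ gives $\Phi_i(q^{-1}\gc)=0$. Since $\gc\subseteq q^{-1}\gc$, it follows that $\gc\subseteq\ga_i$, and hence $\gc=\ga_i$. So $\Phi_i(q^{-1}\ga_i)=0$ for all $q$, that is, $\Phi_i(\ga_i')=0$.

Conversely, an ideal of $\L_i'$ in the kernel is generated by its intersection with $\L_i$, and this intersection lies in $\ga_i$. The claim is proved.

By Theorem \ref{Points}.(2,3), the elements of $S_i$ extend to $K_i$. Therefore $S_i$ can be identified with the set of embeddings $\psi:K_i\ra\O$ such that $\widehat\psi(\ga_i')=0$.

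{\em Step 3: Elements that are $i$-affine for two values of $i$}.

Let $\g$ be $i$-affine. By (\ref{Conj}),
$$\Phi_i\bigl(c^{-1}(\rho(\g)\t\g)(u)\bigr)=\rho(\g)\Phi_i(u)\rho(\g)^{-1}\quad{\rm for\;all}\;\;u\in\L_i'.$$
As $c$ is a unit, the automorphism $\rho(\g)\t\g$ of $\L_i'$ maps $\ga_i'$ to an ideal in the kernel of $\Phi_i$. The same is true for $\g^{-1}$. By Step 2, $\ga_i'$ is stable under $\rho(\g)\t\g$, and so $\psi\mapsto\tg\psi\g^{-1}$ permutes $S_i$.

If this holds for two values of $i$, then $\tg\v\g^{-1}\in S$ for all $\v\in S$, by Theorem \ref{Points}.(2). Since $S$ is finite, (\ref{Equiv}) follows.

{\em Step 4: The elements $\g=e_i(f)$, $f\in K_i$}.

A nonzero element of $R_i$ vanishes at no point of the finite dimensional algebra $\L_i/\ga_i$, so it is invertible there. Hence there is $u\in\L_i$ with $u-1\t f\in\ga_i'$. Then $\xi_i(f)=\Phi_i(u)$, and $\widehat\v(u)=\v(f)$ for $\v\in S$. By (\ref{Inter}),
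$$\xi_i(f)(\v(h))=\widehat\v(u)\,\v(\der_ih)=\v(f\der_ih)$$
for $h\in P_n$, and therefore for all $h\in Q_n$.

Put $\tau(h):=\sum_{\v\in S}\v(h)\in L$. Then $\xi_i(f)(\tau(h))=\tau(f\der_ih)$. The derivation $f\der_i$ is locally nilpotent on $K_i[x_i]$. So, by Lemma \ref{Log}.(2), $\rho(\g)(\tau(h))=\tau(\g h)$ for $h\in K_i[x_i]$. In other words,
$$\sum_{\v\in S}\tg\circ\v=\sum_{\v\in S}\v\circ\g\quad{\rm on}\;\;K_i[x_i].$$
By Dedekind's lemma, the two sums consist of the same homomorphisms of $K_i[x_i]$. The field of fractions of this ring is $Q_n$, so (\ref{Equiv}) holds. $\Box$

\medskip
{\bf The geometric form of the theorem}. Let $\s_1,\ldots,\s_s:\C\ra\C$ be the distinct restrictions to $\C$ of the elements of $S$, and let $r_a$ be the number of $\v\in S$ with $\v|_\C=\s_a$. Each such $\v$ is an $\O$-point of $X^{\s_a}$ lying over the generic point of $X$. In particular, $\g^{\s_a}$ is defined at it for every $\g\in\Bir(X)$. These $r_a$ points form a Galois-stable cycle, that is, an $L$-point of $\Sym^{r_a}(X^{\s_a})$. We obtain a rational map
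$$\pi:Y\dashrightarrow\prod_{a=1}^s\Sym^{r_a}(X^{\s_a}).$$

\begin{corollary}\label{Geom}
Let $\rho$ be as in Theorem \ref{Main}.
\begin{enumerate}
\item $\pi\circ\rho(\g)=(\Sym^{r_1}\g^{\s_1},\ldots,\Sym^{r_s}\g^{\s_s})\circ\pi$ for all $\g\in E(X)$.
\item $n(r_1+\cdots+r_s)\leq\dim Y$. If $X=\P^n$, then $\pi$ is dominant.
\item If $\dim Y<2n$, then $\pi$ is an $E(X)$-equivariant rational map $Y\dashrightarrow X^\s$ for a single embedding $\s$. In particular, for $3\leq n\leq m<2n$, the image of $E(\P^n)$ under any homomorphism $\Cr_n\ra\Cr_m$ that is nontrivial on $\PGL_{n+1}(\C)$ preserves a dominant rational map $\P^m\dashrightarrow\P^n$.
\item The homomorphism $\rho$ is injective on $E(X)$.
\end{enumerate}
\end{corollary}

{\it Proof}. Statement 1 is a restatement of (\ref{Equiv}). Statement 2 follows from Theorem \ref{Main}.(2), and statement 3 follows from statements 1 and 2.

4. Let $\g\in E(X)$ with $\rho(\g)=1$, and let $\v\in S$. By (\ref{Equiv}), $\v':=\v\circ\g\in S$. Then $\v'(x_1)\in\v(Q_n)$, which by Theorem \ref{Main}.(2) is possible only if $\v'=\v$. Hence $\g=1$. $\Box$

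\medskip
{\bf Sharpness}. 1. All the data $(\s_a,r_a)$ occur, since $\Bir(X)$ acts on every product of twisted symmetric powers. In general $\pi$ need not be dominant. If $Z$ is a curve of positive genus, then $\Bir(X)$ preserves the projection to $Z$ and acts on $X\times_ZX$.

2. The theorem fails for $n=2$. Gizatullin \cite{Giz} (see also \cite{Urech}) extended the action of $\PGL_3(\C)$ on the space $\P^5$ of conics to $\Cr_2$. An equivariant map $\pi$ would be defined on the open orbit, and in particular at the conic $x_0^2+x_1^2+x_2^2=0$. Then ${\rm SO}_3(\Q)$ would have a finite orbit in $\P^2$. This is impossible, because ${\rm SO}_3(\Q)$ is Zariski dense in ${\rm SO}_3(\C)$, which is connected and has no fixed point.

3. The subgroup $E(X)$ cannot be replaced by $\Bir(X)$. Zikas \cite{Zikas} proved that $\Cr_3=G*G'$, where $G\supseteq\PGL_4(\C)$ and $G'$ is a nontrivial free product of groups of order two. The retraction onto $G$ is a non-injective homomorphism $\Cr_3\ra\Cr_3$ that is the identity on $\PGL_4(\C)$. Equivariance under all of $\Cr_3$ would make it injective, by the proof of Corollary \ref{Geom}.(4).

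\section{Endomorphisms of Lie algebras of polynomial derivations}\label{ENDO}

In this last section $K=\C$, and Theorem \ref{Points} is applied with $L=Q_n$. Let $W_n:=\Der_\C(P_n)$, and let $\Div_n$ be its subalgebra of divergence-free derivations. Both Lie algebras are simple, and $\Div_n$ is generated by the derivations $f\der_i$ with $f\in R_i$ \cite{Shaf}.

A {\em Keller map} is a tuple $F=(F_1,\ldots,F_n)\in P_n^n$ with constant nonzero Jacobian. It determines derivations $\der_i'\in W_n$ with $\der_i'(F_j)=\delta_{ij}$, and the pull-back
$$F^*:W_n\ra W_n,\qquad\sum_if_i\der_i\mapsto\sum_if_i(F)\der_i',$$
is a Lie algebra monomorphism that preserves $\Div_n$.

\begin{corollary}\label{Keller}
Let $n\geq3$. Every nonzero endomorphism $\Theta$ of the complex Lie algebra $W_n$ or $\Div_n$ is equal to $F^*$ for a unique Keller map $F$.
\end{corollary}

{\it Proof}. By simplicity $\Theta$ is injective, so $\xi_i(f):=\Theta(f\der_i)$ is a nonzero triangular system with $m=n$. By Theorem \ref{Points}, $S=\{\v\}$ and $\v(P_n)\subseteq Q_n$. For $c\in\C$, (\ref{Inter}) gives $\v(c)=\xi_1(c)(\v(x_1))=c\,\xi_1(1)(\v(x_1))=c$.

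Put $F_i:=\v(x_i)$ and $\der_i':=\Theta(\der_i)\in W_n$. The $F_i$ form a transcendence basis of $Q_n$, and (\ref{Inter}) gives
$$\der_i'(F_j)=\delta_{ij},\qquad\Theta(f\der_i)=f(F)\der_i'\quad(f\in R_i).$$
For $j\neq i$, the derivation $F_j^d\der_i'$ is polynomial for all $d\geq1$. As $P_n$ is factorial, $F_j\in P_n$. The coefficients of the $\der_i'$ form a polynomial inverse of the Jacobian matrix of $F$, so $F$ is a Keller map. Now $\Theta$ and $F^*$ agree on generators of $\Div_n$, hence on $\Div_n$. The map $F$ is unique because $F^*(x_j\der_i)=F_jF^*(\der_i)$.

Suppose that $\Theta$ is defined on $W_n$. The difference $\Theta(w)-F^*(w)$ depends only on the divergence $h$ of $w$; denote it by $\beta(h)$. Then $\beta:P_n\ra W_n$ is linear, and
$$\beta(\theta h)=[F^*\theta,\beta(h)]\quad{\rm for\;all}\;\;\theta\in\Div_n.$$
Suppose that $\beta\neq0$, and let $d$ be the least degree of a form $h$ with $\beta(h)\neq0$. For every form $h$ of degree $d$, $\beta(h)$ commutes with all the $\der_i'$ and so lies in $\sum_i\C\der_i'$. This gives a nonzero homomorphism of ${\rm sl}_n$-modules from the forms of degree $d$ to the dual of the linear forms. For $n\geq3$ these simple modules are not isomorphic, a contradiction. $\Box$

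\medskip
It was known that non-invertible Keller maps give non-surjective endomorphisms \cite{KR}, and such maps are now known to exist for all $n\geq3$ (Alp\"oge's example, see \cite{Gao}). Corollary \ref{Keller} shows that they account for every failure of the theorem of \cite{Bav-Mon} to extend from $\ggu_n$ to $W_n$ and $\Div_n$.

\small{
\begin{thebibliography}{99}

\bibitem{Bav-Un} V. V. Bavula, Lie algebras of triangular polynomial derivations and an isomorphism criterion for their Lie factor algebras, arXiv:1204.4908.

\bibitem{Bav-Mon} V. V. Bavula, Every monomorphism of the Lie algebra of triangular polynomial derivations is an automorphism, {\em C. R. Math. Acad. Sci. Paris} {\bf 350} (2012).

\bibitem{Bav-Dn} V. V. Bavula, The group of automorphisms of the Lie algebra of derivations of a polynomial algebra, {\em J. Algebra Appl.} {\bf 16} (2017).

\bibitem{Cantat} S. Cantat, Morphisms between Cremona groups, and characterization of rational varieties, {\em Compos. Math.} {\bf 150} (2014).

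\bibitem{Chen-Mann} L. Chen and K. Mann, Structure theorems for actions of homeomorphism groups, {\em Duke Math. J.} {\bf 172} (2023).

\bibitem{CERUvS} N. Chen, L. Esser, A. Regeta, C. Urech and I. van Santen, Characterizing varieties using birational transformations, arXiv:2512.02837.

\bibitem{Conrad} B. Conrad, Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem, {\em Enseign. Math.} {\bf 52} (2006).

\bibitem{Gao} S. Gao, Counterexamples to the Jacobian conjecture in dimensions greater than two, arXiv:2608.00222.

\bibitem{Giz} M. Gizatullin, On some tensor representations of the Cremona group of the projective plane, in {\em New trends in algebraic geometry}, London Math. Soc. Lecture Note Ser. {\bf 264} (1999).

\bibitem{Grab} J. Grabowski, Isomorphisms and ideals of the Lie algebras of vector fields, {\em Invent. Math.} {\bf 50} (1978).

\bibitem{KR} H. Kraft and A. Regeta, Automorphisms of the Lie algebra of vector fields on affine $n$-space, {\em J. Eur. Math. Soc.} {\bf 19} (2017).

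\bibitem{RUvS} A. Regeta, C. Urech and I. van Santen, Group theoretical characterizations of rationality, {\em Invent. Math.} (2025), arXiv:2409.07864.

\bibitem{Shaf} I. R. Shafarevich, On some infinite-dimensional groups II, {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 45} (1981).

\bibitem{SP} M. E. Shanks and L. E. Pursell, The Lie algebra of a smooth manifold, {\em Proc. Amer. Math. Soc.} {\bf 5} (1954).

\bibitem{Urech} C. Urech, On homomorphisms between Cremona groups, {\em Ann. Inst. Fourier} {\bf 68} (2018), arXiv:1603.03294.

\bibitem{Weil} A. Weil, On algebraic groups of transformations, {\em Amer. J. Math.} {\bf 77} (1955).

\bibitem{Zikas} S. Zikas, Rigid birational involutions of $\P^3$ and cubic threefolds, {\em J. \'Ec. polytech. Math.} {\bf 10} (2023), arXiv:2111.04711.

\end{thebibliography}
}

\end{document}
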